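\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem*{conj*}{Isomorphism Conjecture}
\newtheorem*{klem*}{Key Lemma}
\newtheorem{thmx}{Theorem}
\newtheorem{propx}[thmx]{Proposition}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{lem}{Lemma}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fra}{\mathfrak{a}}
\newcommand{\frk}{\mathfrak{k}}
\newcommand{\frs}{\mathfrak{s}}
\newcommand{\clP}{\mathcal{P}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\Hb}{\mathrm{H}_{\mathrm{b}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Fix}{Fix}

\begin{document}

\title[Degree-three bounded cohomology via the Bruhat decomposition]{Degree-three bounded cohomology of complex simple Lie groups via the Bruhat decomposition}
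\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Monod's isomorphism conjecture in degree three for all connected complex simple Lie groups. For the classical types this is a theorem of De la Cruz Mengual, obtained by stabilization. Our argument treats all types at once. Amenability provides a primitive that is invariant under a Borel subgroup, and the Bruhat decomposition shows that it is invariant under the whole group up to a bounded error. A small addition covers all connected semisimple Lie groups with finite center.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of main result}
The continuous bounded cohomology $\Hb^\ast(G)$ of a locally compact group is defined like its continuous cohomology $\HH^\ast(G)$, except that cochains must be bounded \cite{Monod-Book}. Coefficients will always be real and trivial. For a semisimple Lie group, $\HH^\ast(G)$ is computed by invariant differential forms, while $\Hb^\ast(G)$ is unknown in most degrees. The expected answer goes back to \cite[Problem A]{Monod-ICM}.

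\begin{conj*}
If $G$ is a connected semisimple Lie group with finite center, then the comparison map $\Hb^q(G)\to\HH^q(G)$, induced by the inclusion of bounded cochains, is bijective for all $q$.
\end{conj*}

Degree two is due to Burger and Monod \cite{BM1}. Degree three has been approached one family at a time: $\SL_2$ in \cite{Bloch,BM2}, $\SL_n(\R)$ in \cite{Monod-Stab}, $\SL_n(\C)$ in \cite{Goncharov,Monod-Stab,BBI}, and isometry groups of real and complex hyperbolic spaces in \cite{Pieters,BS1,BS2}. De la Cruz Mengual \cite[Thm.~1]{DM} settled it for all complex simple groups of classical type. We give a new proof of his theorem, in which the type plays no role.

\begin{thmx}\label{main}
Let $G$ be a connected complex simple Lie group, classical or exceptional. Then the comparison map $\Hb^3(G)\to\HH^3(G)$ is an isomorphism, and both spaces are one-dimensional.
\end{thmx}

\subsection{The role of the Borel subgroup}
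The proof in \cite{DM} descends along each classical family to a group of type $\mathbf A$. It combines the stability theorem of \cite{DMH} with a spectral sequence and with cross-ratio coordinates on configurations of four and five isotropic points, a method called secondary stability there. It then appeals to the case of $\SL_n(\C)$, and type $\mathbf D$ requires an additional dilogarithm computation on $\SO_4(\C)$. The method has been developed further in Blatz's thesis \cite{Blatz}; we rely on the account in \cite{GCQ}, where it is applied in degree four.

We use none of these results, nor any known case of the conjecture. Our inputs are the van Est isomorphism, the vanishing of bounded cohomology for solvable groups, and basic structure theory. Injectivity is an immediate consequence of the following statement about continuous cochains on the symmetric space $X$ of $G$.

\begin{klem*}
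Let $f$ be a $G$-invariant $2$-cochain on $X$ whose coboundary $\delta f$ is bounded. Then there is a $G$-invariant $1$-cochain $\bar\beta$ such that $f-\delta\bar\beta$ is bounded.
\end{klem*}

The proof, given in Section~\ref{sec:key}, has three steps. We first find such a $1$-cochain $\beta$ that is invariant only under a Borel subgroup. We then show that each simple reflection changes $\beta$ by a bounded amount. The geometric reason is that every point of hyperbolic $3$-space is fixed by a half-turn reversing a given geodesic. Finally, the Bruhat decomposition bounds $g\beta-\beta$ uniformly in $g\in G$, and we average.

The first step borrows from Monod \cite{Monod-Infty} the idea of restricting to a minimal parabolic subgroup and using the Weyl group action on the cohomology of a split torus. The last step imitates the familiar use of bounded generation to bound quasimorphisms.

\subsection{Non-triviality of $\Hb^3$}
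Since $\HH^3(G)$ is one-dimensional, surjectivity amounts to exhibiting a single class.

\begin{propx}\label{borel}
Every non-trivial holomorphic representation $\rho$ of $G$ gives rise to a class $b_\rho\in\Hb^3(G)$ whose image in $\HH^3(G)$ is non-zero.
\end{propx}

The class $b_\rho$ is a pull-back of the Borel class of $\GL_m(\C)$. Its boundedness is due to Goncharov \cite{Goncharov} and Bucher--Burger--Iozzi \cite{BBI}, and could simply be quoted, as it is in \cite{DM}. To keep the proof self-contained, we derive it in Section~\ref{sec:borel} from a direct estimate of Hamida's integral formula \cite{Hamida}.

The stability and restriction theorems \cite[Thms.~2 and~3]{DM} now come out as special cases of a corollary.

\begin{corx}\label{stability}
Every non-trivial holomorphic homomorphism between connected complex simple Lie groups induces an isomorphism on $\Hb^3$.
\end{corx}

\subsection{Outlook}
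The complex structure enters the proof of the Key Lemma only through the half-turns. Section~\ref{sec:real}, which is not needed for Theorem~\ref{main}, replaces them by thin triangles and obtains the following.

\begin{thmx}\label{real}
The isomorphism conjecture holds in degree three for every connected semisimple Lie group with finite center.
\end{thmx}

Our estimates are not sharp, and they leave open the question on Gromov norms in type $\mathbf D$ raised in \cite{DM}.

\section{Notation and standing assumptions}

\subsection{Standing assumptions}
Until Section~\ref{sec:real}, $G$ is a connected complex simple Lie group; see \cite[Chs.~VI--VII]{Knapp} for the structure theory. Fix an Iwasawa decomposition $G=NAK$. Let $M$ be the centralizer of $A$ in $K$, let $B=MAN$ be the Borel subgroup, and let $W$ be the Weyl group, acting on the Lie algebra $\fra$ of $A$. The solvable group $S=NA$ acts simply transitively on $X=G/K$. We write $o$ for the base point of $X$.

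For each simple root $\alpha$ there is a homomorphism $\iota_\alpha\colon\SL_2(\C)\to G$ that maps $\SU_2$ into $K$, the diagonal matrices into $MA$, and the upper unitriangular matrices onto the root group $N_\alpha$. The reflection $s_\alpha\in W$ is represented by
\[
 n_\alpha=\iota_\alpha(\nu)\in K,\qquad \nu=\begin{pmatrix}0&\sqrt{-1}\\ \sqrt{-1}&0\end{pmatrix}.
\]
The remaining positive root groups generate a subgroup $N^\alpha$ with $N=N^\alpha N_\alpha$. The subgroup $B^\alpha=MAN^\alpha$ of $B$ is normalized by $n_\alpha$.

\subsection{Notation on cochains}
A \emph{$q$-cochain} is a continuous function $f\colon X^{q+1}\to\R$. We put
\[
 (gf)(x_0,\dots,x_q)=f(g^{-1}x_0,\dots,g^{-1}x_q),\qquad
 \delta f=\sum_i(-1)^i f(\dots,\widehat{x_i},\dots).
\]
We write $F\approx F'$ if $F-F'$ is bounded as a function of all its variables. We use three standard facts, in which $L$ stands for $G$ or $S$.
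\begin{itemize}
\item[(H1)] The $L$-invariant cochains compute $\HH^\ast(L)$, the bounded ones compute $\Hb^\ast(L)$, and the inclusion induces the comparison map \cite[Ch.~III]{Guichardet}, \cite[\S7.4]{Monod-Book}.
\item[(H2)] The continuous bounded cohomology of a solvable Lie group vanishes in positive degrees \cite[\S7.5]{Monod-Book}.
\item[(H3)] (van Est) $\HH^\ast(L)$ is isomorphic to the cohomology of the complex of $L$-invariant differential forms on $X$. The form attached to a smooth $q$-cocycle is obtained by differentiating once in each of the last $q$ variables along the diagonal, and antisymmetrizing \cite[Ch.~III, \S7]{Guichardet}.
\end{itemize}

We need (H3) in two cases. For $L=G$, all invariant forms are closed and $T_oX=\sqrt{-1}\,\frk$, where $\frk$ is the Lie algebra of $K$. Hence $\HH^3(G)$ is the space $(\Lambda^3\frk^\ast)^K$ of invariant $3$-forms. It is one-dimensional because $\frk$ is simple \cite{GHV}.

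For $L=S$, the complex of invariant forms is $\Lambda^\ast\frs^\ast$, where $\frs$ is the Lie algebra of $S$. The algebra $\fra$ acts diagonalizably on this complex, and trivially on its cohomology. So the cohomology is carried by the zero weight space, which is $\Lambda^\ast\fra^\ast$. To make this explicit, set
\[
 \ell(x,y)=\log a'-\log a\qquad\text{for } x\in Nao,\ y\in Na'o,\ a,a'\in A.
\]
This is a $B$-invariant $1$-cocycle with values in $\fra$. Every class in $\HH^2(S)$ is then represented by a cocycle of the form
\begin{equation}\label{H2S}
 z_\Omega(x_0,x_1,x_2)=\Omega\big(\ell(x_0,x_1),\ell(x_1,x_2)\big),\qquad \Omega\in\Lambda^2\fra^\ast.
\end{equation}

\section{Proof of Key Lemma}\label{sec:key}

Fix a $G$-invariant $2$-cochain $f$ with $\delta f$ bounded.

\subsection{A Borel-invariant primitive}

\begin{lem}\label{primitive}
There is a $B$-invariant $1$-cochain $\beta$ with $\delta\beta\approx f$ such that the function $\phi(Y)=\beta(o,e^Yo)$ on $\fra$ satisfies $\phi\circ w\approx\phi$ for all $w\in W$.
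\end{lem}

\begin{proof}
By (H2), $\delta f$ has a bounded $S$-invariant primitive, so $f$ is at bounded distance from an $S$-invariant cocycle. By \eqref{H2S}, we obtain $f\approx\delta\beta+z_\Omega$ for some $S$-invariant $\beta$ and some $\Omega$. The compact group $M$ normalizes $S$ and fixes $f$ and $z_\Omega$. After averaging over $M$, we may thus assume that $\beta$ is $B$-invariant.

The function $F(Y,Z)=f(o,e^Yo,e^{Y+Z}o)$ on $\fra\times\fra$ is $W$-invariant, and
\begin{equation}\label{flat}
 F(Y,Z)\approx\phi(Y)+\phi(Z)-\phi(Y+Z)+\Omega(Y,Z).
\end{equation}
Hence $2\Omega(Y,Z)\approx F(Y,Z)-F(Z,Y)$. For $w\in W$, the bilinear form $w\Omega-\Omega$ is therefore bounded, and so it is zero. Invariance under $s_\alpha$ forces $\Omega(\alpha^\vee,\cdot)$ to vanish on $\ker\alpha$, and it also vanishes on the coroot $\alpha^\vee$. Since the simple coroots span $\fra$, we get $\Omega=0$, that is, $\delta\beta\approx f$.

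As $F$ is $W$-invariant, \eqref{flat} also holds for the average $\bar\phi=|W|^{-1}\sum_w\phi\circ w$ in place of $\phi$. Thus $\phi-\bar\phi$ is additive up to a bounded error. By (H2) in degree two, $\phi-\bar\phi\approx\mu$ for some $\mu\in\fra^\ast$. Replace $\beta$ by $\beta-\mu\circ\ell$. This does not change $\delta\beta$, and the new $\phi$ is at bounded distance from the $W$-invariant function $\bar\phi$.
\end{proof}

\subsection{The effect of a simple reflection}
Let $\alpha$ be a simple root, and let $\Fix(n_\alpha)\subset X$ be the fixed point set of $n_\alpha$.

\begin{lem}\label{halfturn}
There is a compact set $C\subset B^\alpha$ such that $X=ACA\cdot\Fix(n_\alpha)$.
\end{lem}

\begin{proof}
Let $g\in\SL_2(\C)$. Choose $t=\mathrm{diag}(\lambda,\lambda^{-1})$ so that the positive definite matrix $P=t\,gg^\ast t^\ast$ has equal diagonal entries and real off-diagonal entries; the first condition fixes $|\lambda|$, and the second is met by choosing $\arg\lambda$. Then $P^{1/2}$ commutes with $\nu$, and $tg\in P^{1/2}\SU_2$. So $n_\alpha$ fixes the point $\iota_\alpha(tg)o=\iota_\alpha(P^{1/2})o$. In particular $N_\alpha o\subset MA\cdot\Fix(n_\alpha)$, whence
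\[
 X=N^\alpha AN_\alpha\, o=N^\alpha MA\cdot\Fix(n_\alpha).
\]
Let $C_0$ be a compact identity neighborhood in $N^\alpha$. Conjugation by a suitable element of $A$ contracts $N$, so $N^\alpha\subset AC_0A$. We may take $C=C_0M$.
\end{proof}

\begin{lem}\label{reflection}
For $\beta$ as in Lemma~\ref{primitive}, the cochain $u=n_\alpha\beta-\beta$ is bounded.
\end{lem}

\begin{proof}
Since $\delta u\approx n_\alpha f-f=0$, the function $\psi(x)=u(o,x)$ satisfies
\begin{equation}\label{upsi}
 u(x,y)\approx\psi(y)-\psi(x).
\end{equation}
It is thus enough to bound $\psi$. Both $\beta$ and $n_\alpha\beta$ are $B^\alpha$-invariant, so $u(ho,hx)=\psi(x)$ for $h\in B^\alpha$. Now \eqref{upsi} gives
\begin{equation}\label{quasi}
 \psi(hx)\approx\psi(ho)+\psi(x)\qquad(h\in B^\alpha,\ x\in X).
\end{equation}
The function $\psi$ is bounded on $Ao$, because $\psi(e^Yo)=\phi(s_\alpha Y)-\phi(Y)$. It is bounded on $Co$ by continuity. It vanishes on $\Fix(n_\alpha)$, because $n_\alpha$ also fixes $o$. Three applications of \eqref{quasi} show that $\psi$ is bounded on $ACA\cdot\Fix(n_\alpha)=X$.
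\end{proof}

\subsection{End of proof of Key Lemma}
The function $g\mapsto\|g\beta-\beta\|_\infty$ on $G$ is subadditive, vanishes on $B$, and is finite at each $n_\alpha$. By the Bruhat decomposition, every $g\in G$ can be written as $b\,n_{\alpha_1}\cdots n_{\alpha_k}b'$ with $b,b'\in B$ and $k\le|W|$. Hence
\[
 R=\sup_{g\in G}\|g\beta-\beta\|_\infty<\infty.
\]
Using the Haar probability measure of $K$, define a $G$-invariant $1$-cochain by
\[
 \bar\beta(go,y)=\int_K\beta(o,kg^{-1}y)\,dk=\int_K(gk^{-1}\beta)(go,y)\,dk.
\]
The second expression shows that $\|\bar\beta-\beta\|_\infty\le R$. Therefore $\delta\bar\beta\approx\delta\beta\approx f$. \qed

\section{Proof of Proposition~\ref{borel}}\label{sec:borel}

\subsection{The Borel cocycle}
Let $\clP$ be the convex cone of positive definite Hermitian $m\times m$ matrices, on which $\GL_m(\C)$ acts by $P\mapsto gPg^\ast$. The $3$-form $\omega=\frac13\operatorname{Im}\tr\big((P^{-1}dP)^3\big)$ on $\clP$ is invariant and closed. At the identity matrix it is given by
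\[
 \omega_I(Y_1,Y_2,Y_3)=\operatorname{Im}\tr\big(Y_1[Y_2,Y_3]\big).
\]
Following \cite{Hamida}, let $c(P_0,\dots,P_3)$ be the integral of $\omega$ over the affine simplex with vertices $P_0,\dots,P_3$. The function $c$ is smooth and invariant, and it is a cocycle by Stokes' theorem.

\begin{lem}\label{bounded}
The cocycle $c$ is bounded.
\end{lem}

\begin{proof}
We write $\lesssim$ for inequalities up to a factor depending only on $m$, and $\|\cdot\|$ for the Hilbert--Schmidt norm. Vectors $s,v\in\R^3$ are given the extra coordinate $s_0=v_0=0$. Put
\[
 P=P(s)=\sum_{i=0}^3e^{s_i}P_i,\qquad T_i=e^{s_i}P^{-1/2}P_iP^{-1/2},\qquad T_v=\sum_{i=0}^3 v_iT_i.
\]
Then $T_i\ge0$ and $\sum_iT_i=I$. Up to a scalar factor, $P(s)$ parametrizes the interior of the simplex. The factor is irrelevant, since $\omega$ is scale-invariant and vanishes on the radial direction. Therefore
\[
 |c(P_0,\dots,P_3)|\le\int_{\R^3}\tau(s)\,ds,\qquad\text{where }\tau=|\omega_I(T_1,T_2,T_3)|.
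\]
We estimate $\tau$ by computing $Q(v)=\partial_v^2\log\det P(s)$ in two ways.

First, direct differentiation gives
\[
 Q(v)=\sum_iv_i^2\tr T_i-\tr T_v^2=\sum_{0\le i<j\le3}(v_i-v_j)^2\tr(T_iT_j).
\]
We have $[T_v,T_j]=\sum_i(v_i-v_j)[T_i,T_j]$. Moreover $\|T_iT_j\|^2=\tr(T_i^2T_j^2)\le\tr(T_iT_j)$, since $0\le T_i^2\le T_i$. Thus $\|[T_v,T_j]\|\lesssim Q(v)^{1/2}$ for all $j$. If $(v,v',v'')$ is an orthonormal basis of $\R^3$, then $\tau=|\omega_I(T_{v''},T_v,T_{v'})|$. Hence
\begin{equation}\label{tauQ}
 \tau\lesssim Q(v)^{1/2}\qquad\text{for every unit vector }v.
\end{equation}

Second, apply the Cauchy--Binet formula to $P=EE^\ast$, where $E$ is the $m\times4m$ matrix with blocks $e^{s_i/2}P_i^{1/2}$. This gives
\[
 \det P(s)=\sum_{k\in\Sigma}a_ke^{\langle k,s\rangle},\qquad a_k>0,\quad\Sigma\subset\{0,\dots,m\}^3.
\]
The set $\Sigma$ contains $0$ and $m$ times each standard basis vector, so its affine span is $\R^3$. In these terms, $Q(v)$ is the variance of $\langle k,v\rangle$ for the probability weights $p_k=a_ke^{\langle k,s\rangle}/\det P(s)$.

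Given $s$, choose $k_0,\dots,k_3\in\Sigma$ successively, each of maximal weight among the points outside the affine span of its predecessors. Let $v$ be a unit normal to the plane through $k_0,k_1,k_2$. Every point of $\Sigma$ off this plane has weight at most $p_{k_3}$, so
\[
 Q(v)\le\sum_kp_k\langle k-k_0,v\rangle^2\lesssim p_{k_3}\le\frac{p_{k_3}}{p_{k_0}}=e^{-\|y(s)\|_\infty},
\]
where $y(s)\in\R^3$ has coordinates
\[
 y_j(s)=\log\frac{p_{k_j}}{p_{k_0}}=\langle k_j-k_0,s\rangle+\log\frac{a_{k_j}}{a_{k_0}},\qquad j=1,2,3.
\]
By \eqref{tauQ}, we conclude that $\tau(s)\lesssim\sum e^{-\|y(s)\|_\infty/2}$ for all $s$, where the sum runs over all affinely independent quadruples $(k_0,\dots,k_3)$ in $\Sigma$. There are at most $(m+1)^{12}$ of them. For each one, $s\mapsto y(s)$ is an affine map whose Jacobian is a non-zero integer. Hence $\int\tau\,ds\lesssim\int_{\R^3}e^{-\|y\|_\infty/2}\,dy$, which is finite and independent of the $P_i$.
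\end{proof}

\subsection{End of proof of Proposition~\ref{borel}}
Write $\rho\colon G\to\GL_m(\C)$ in a basis for which $\rho(K)$ is unitary. Then $go\mapsto\rho(g)\rho(g)^\ast$ is an equivariant map $X\to\clP$. Let $b_\rho\in\Hb^3(G)$ be the class of the pull-back of $c$ under this map.

The mixed derivative of $c(P,\cdot,\cdot,\cdot)$ at $(P,P,P)$ is $\omega_P/6$. By (H3), the image of $b_\rho$ in $\HH^3(G)$ therefore corresponds to a non-zero multiple of the pull-back of $\omega$ to $X$. The tangent space $T_oX$ is mapped onto $V=\sqrt{-1}\,d\rho(\frk)$. As $\frk$ is simple and $d\rho\neq0$, there are $Y_2,Y_3\in V$ that do not commute. Then $Y_1=\sqrt{-1}\,[Y_2,Y_3]$ lies in $V$, and $\omega_I(Y_1,Y_2,Y_3)=-\tr Y_1^2\neq0$. So the pull-back of $\omega$ is non-zero. \qed

\section{Proof of Theorem~\ref{main}}

By (H1), a class in the kernel of the comparison map is represented by a bounded cocycle $\delta f$, where $f$ is a $G$-invariant $2$-cochain. The Key Lemma provides the bounded $G$-invariant primitive $f-\delta\bar\beta$, so the class is zero. Thus the comparison map is injective. Its target is one-dimensional, and it is non-zero by Proposition~\ref{borel} applied to the adjoint representation. \qed

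\begin{proof}[Proof of Corollary~\ref{stability}]
Let $\varphi\colon G\to G'$ be such a homomorphism, and choose the maximal compact subgroup of $G'$ to contain $\varphi(K)$. If $\rho$ is the adjoint representation of $G'$, then $\rho\circ\varphi$ is non-trivial and $\varphi^\ast b_\rho=b_{\rho\circ\varphi}\neq0$. Both spaces are one-dimensional by Theorem~\ref{main}.
\end{proof}

\section{About real semisimple groups}\label{sec:real}

\begin{proof}[Proof of Theorem~\ref{real}]
Let $G$ be connected semisimple with finite center. We keep the notation, with restricted roots in place of roots, so that $B$ is a minimal parabolic subgroup. For a simple root $\alpha$, let $G_\alpha$ be the connected subgroup of real rank one generated by the root spaces of the multiples of $\alpha$. Put $N_\alpha=N\cap G_\alpha$ and $A_\alpha=A\cap G_\alpha$, and choose $n_\alpha\in K\cap G_\alpha$.

Only Lemma~\ref{halfturn} needs replacing in Section~\ref{sec:key}. Its last step still gives $X=ACA\cdot X_\alpha$, where $X_\alpha=G_\alpha o$ is a rank-one symmetric space. For injectivity it thus suffices to show that the function $\psi$ of Lemma~\ref{reflection} is bounded on $X_\alpha$.

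Let $\xi$ and $\eta=n_\alpha\xi$ be the ends of the geodesic $\gamma=A_\alpha o$, where $\xi$ is the end fixed by $N_\alpha$. The stabilizer of $\xi$ in $G_\alpha$ lies in $B$. We can therefore define $\beta_{g\xi}=g\beta$ for $g\in G_\alpha$, and then $u=\beta_\eta-\beta_\xi$.

Fix $r>0$. By \eqref{upsi} and \eqref{quasi}, $u$ is bounded on pairs of points of $X_\alpha$ within distance $r$ of $\gamma$. The group $G_\alpha$ is transitive on pairs of distinct boundary points. Hence, for all $\zeta\ne\zeta'$ in $\partial X_\alpha$, the same bound holds for $\beta_\zeta-\beta_{\zeta'}$ on pairs of points within distance $r$ of the geodesic $(\zeta,\zeta')$.

Every point of $X_\alpha$ has the form $ax$, where $a\in A_\alpha$ and $x$ lies on a ray $[o,\zeta)$ perpendicular to $\gamma$. Triangles in $X_\alpha$ are uniformly thin, so this ray stays within distance $r$ of both $(\xi,\zeta)$ and $(\eta,\zeta)$, for some $r$ depending only on $X_\alpha$. Consequently
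\[
 \psi(x)=(\beta_\eta-\beta_\zeta)(o,x)+(\beta_\zeta-\beta_\xi)(o,x)
\]
is uniformly bounded, and so is $\psi(ax)$ by \eqref{quasi}. This proves injectivity.

For surjectivity, note that the irreducible factors of $X$ carry no invariant $1$-forms. Every invariant $3$-form on $X$ is therefore a sum of forms pulled back from the factors. By \cite[Thm.~1]{DM-JLT}, a connected simple Lie group with finite center has non-zero $\HH^3$ only if it is complex. For those factors, Proposition~\ref{borel} supplies bounded representatives.
\end{proof}

\end{document}
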